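\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Type II collapse for the Euler--Poisson system]{Type II gravitational collapse at prescribed rates for the energy supercritical Euler--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional gravitational Euler--Poisson system with pressure $\rho^\gamma/\gamma$ in the range $1\le\gamma<6/5$, which includes the isothermal gas. We construct radial solutions with smooth data, finite mass and finite energy that collapse by concentrating the Lane--Emden equilibrium $Q$:
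\[
\rho(t,x)\sim\lambda(t)^{-a}Q\big(x/\lambda(t)\big),\qquad a=\frac{2}{2-\gamma}.
\]
Up to a small constant factor, $\lambda$ is any nonnegative function all of whose positive powers are smooth. In particular, the central density can blow up faster than any given function. The Mach number tends to zero at the singularity, and at the collapse time the gas agrees to infinite order at the centre with the singular equilibrium at rest. For $\gamma=1$ this is the singular isothermal sphere, the initial state of Shu's model of star formation. The solutions continue past collapse without shocks or loss of energy, and any compact set can be their set of singular times. The proof uses an expansion driven by the algebraic tail of $Q$ and energy estimates in which the radius is the evolution variable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

A self-gravitating barotropic gas in $\R^3$ is described by the Euler--Poisson system
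\begin{equation}\label{EP}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho\bu)=0,\\
&\partial_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla P(\rho)+\rho\nabla\Phi=0,\\
&\Delta\Phi=\rho,
\end{aligned}
\right.
\end{equation}
where $P(\rho)=\rho^\gamma/\gamma$ and $\nabla\Phi\to0$ at spatial infinity. Regular solutions conserve
\[
M=\int_{\R^3}\rho\ud x,\qquad
E=\int_{\R^3}\Big(\frac12\rho|\bu|^2+e(\rho)-\frac12|\nabla\Phi|^2\Big)\ud x,
\]
with $e(\rho)=\rho^\gamma/(\gamma(\gamma-1))$ for $\gamma>1$ and $e(\rho)=\rho\log\rho$ for $\gamma=1$. We call $(\rho,\bu)$ a weak solution if \eqref{EP} holds in distributions, the gravitational force being written as
\[
\rho\nabla\Phi=\dv\Big(\nabla\Phi\otimes\nabla\Phi-\frac12|\nabla\Phi|^2I\Big).
\]

Set
\[
\beta=\gamma-1,\qquad a=\frac2{2-\gamma},\qquad \kappa=\frac52-a,
\]
so that $a\beta=a-2$. For $\Theta>0$, the transformation
\begin{equation}\label{scaling}
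(\rho,\bu)(t,x)\longmapsto\big(\Theta^{-a}\rho,\ \Theta^{1-a/2}\bu\big)\big(\Theta^{-a/2}t,\Theta^{-1}x\big)
\end{equation}
preserves \eqref{EP} and multiplies the kinetic and gravitational energies by $\Theta^{2\kappa}$. We restrict attention to the energy supercritical range
\[
1\le\gamma<\frac65,\qquad\text{that is,}\qquad 0<\kappa\le\frac12.
\]
The scale-invariant rate of collapse at a time $t_0$ is the free-fall rate $\|\rho(t)\|_{L^\infty}\sim|t-t_0|^{-2}$. We say that the collapse is of \emph{type II} if $|t-t_0|^2\|\rho(t)\|_{L^\infty}$ is unbounded.

For radial flows we write $r=|x|$, $\bu=u\,x/r$, $\nabla\Phi=m\,x/r^3$, $\sigma=\log\rho$, and we denote the sound speed by $c=\rho^{\beta/2}$. Then \eqref{EP} reads
\begin{equation}\label{radial}
\left\{
\begin{aligned}
&\partial_t\sigma+u\partial_r\sigma+\partial_ru+2u/r=0,\\
&\partial_tu+u\partial_ru+c^2\partial_r\sigma+m/r^2=0,\\
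&\partial_rm=r^2\rho,
\end{aligned}
\right.
\end{equation}
together with $m\to0$ as $r\to0$. The Lane--Emden equilibrium $Q$ is defined by
\begin{equation}\label{LE}
Q^{\beta-1}Q'(r)=-\frac1{r^2}\int_0^rQ(s)s^2\ud s,\qquad Q(0)=1.
\end{equation}
There is also a singular equilibrium,
\[
Q_*(r)=c_*r^{-a},\qquad c_*=\big(a(3-a)\big)^{a/2},\qquad m_*(r)=\frac{c_*}{3-a}\,r^{3-a}.
\]
For $\gamma=1$ it is the \emph{singular isothermal sphere} $2r^{-2}$. The profile $Q$ approaches $Q_*$ slowly:
\begin{equation}\label{tail}
Q(r)=Q_*(r)\big(1+O(r^{-\kappa})\big),\qquad r\to\infty.
\end{equation}
We put $Q_\lambda(r)=\lambda^{-a}Q(r/\lambda)$ for $\lambda>0$, and $Q_\lambda=Q_*$ for $\lambda=0$.

\subsection{Previous results}

For the isothermal gas, Larson \cite{Larson} and Penston \cite{Penston} found a self-similar collapse numerically. Its existence was proved by Guo, Had\v zi\'c and Jang \cite{GHJ-LP}, and its radial stability by these authors and Schrecker \cite{GHJS-stab}. The polytropic profiles of Yahil \cite{Yahil} were constructed for $1<\gamma<4/3$ in \cite{GHJS}. In the same range, \cite{GHJ-dust} gives collapsing stars that follow a pressureless flow. Hunter \cite{Hunter} discovered a further sequence of self-similar solutions. Sandine \cite{Sandine1,Sandine2} constructed infinitely many profiles of this kind, for $\gamma=1$ and for energy supercritical polytropes, by matching a Lane--Emden core to the singular equilibrium. These are the solutions closest to ours; their core has a size that is a fixed small multiple of the self-similar scale.

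All these solutions collapse at the free-fall rate. At $\gamma=4/3$ an additional symmetry produces the homologous family of Goldreich and Weber \cite{GW}, which contains solutions with density of order $|t-t_0|^{-3}$; see \cite{ChenLin} for recent work on white dwarfs and further references. We know of no earlier construction of type II collapse for $\gamma<4/3$.

A related question comes from star formation. Shu \cite{Shu} proposed that an isothermal cloud first condenses quasi-statically to the singular isothermal sphere, and his inside-out collapse starts from that state at rest. The proposal has been contested, because strongly concentrated equilibria are unstable and a cloud is expected to enter dynamical collapse long before it reaches the singular one; see \cite{Hunter,WBFW}. The mathematical question is whether \eqref{EP} allows such an evolution at all.

For other equations, concentration of a stationary solution at a prescribed rate goes back to Krieger, Schlag and Tataru \cite{KST} and, for Schr\"odinger maps, to Perelman \cite{Perelman}. In the supercritical regime, quantized type II rates were obtained by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Collot \cite{Collot}. Bahouri, Marachli and Perelman \cite{BMP} obtained a continuum of rates for timelike minimal hypersurfaces near the Simons cone. Recently Li \cite{Li} did so for the focusing supercritical nonlinear Schr\"odinger equation, using the algebraic tail of the ground state to carry a prescribed scale from the core to the surrounding field. The supercritical constructions just cited rely on the stability of the singular solution, as expressed by the Joseph--Lundgren condition \cite{JL}. That condition fails for \eqref{EP} throughout our range. When it fails for the semilinear heat equation, radial type II blowup is excluded under standard hypotheses by Matano and Merle \cite{MM}.

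We are therefore led to ask: \emph{can a smooth self-gravitating gas collapse quasi-statically onto the singular equilibrium, and at what rates?} We show that it can, and that there is no upper bound on the rate.

\subsection{Main result}

We call a function $\lambda_1:\R\to[0,\infty)$ \emph{admissible} if
\[
\lambda_1^\eta\in C^\infty(\R)\qquad\text{for every }\eta>0.
\]
For instance, $\exp(-|t|^{-\theta})$ is admissible for every $\theta>0$. So is $\exp(-1/\delta(t))$ for every smooth $\delta\ge0$. In both cases the value is $0$ where the exponent is infinite.

\begin{theorem}[Type II collapse]\label{main}
Let $1\le\gamma<6/5$, let $\lambda_1$ be admissible, and let $T,r_0>0$. Put $K=\{t\in[-T,T]:\lambda_1(t)=0\}$. There is $\eps_0>0$ such that, for $0<\eps\le\eps_0$ and $\lambda=\eps\lambda_1$, system \eqref{EP} has a radial solution
\[
(\rho,\bu)\in C^\infty\big(([-T,T]\times\R^3)\setminus(K\times\{0\})\big),\qquad\rho>0,
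\]
with the following properties.

\smallskip
\noindent{\rm (i) Prescribed rate.} For $t\in[-T,T]\setminus K$,
\[
\rho(t,0)=\lambda(t)^{-a}.
\]

\noindent{\rm (ii) Quasi-static profile.} For every $N\ge1$, for $|t|\le T$ and $0<|x|\le r_0$,
\begin{equation}\label{profile}
\begin{aligned}
\Big|\frac{\rho(t,x)}{Q_{\lambda(t)}(|x|)}-1\Big|&\le C\lambda(t)^{\kappa/2}|x|^{3/2}+C_N\eps^{\kappa/2}|x|^N,\\
|\bu(t,x)|&\le C\lambda(t)^{\kappa/2}|x|^{1-\kappa}+C_N\eps^{\kappa/2}|x|^N,
\end{aligned}
\end{equation}
with constants independent of $\eps$. In particular, if $t_0\in K$, then for every $N$,
\[
\rho(t_0,x)=c_*|x|^{-a}\big(1+O(|x|^N)\big),\qquad\bu(t_0,x)=O(|x|^N),\qquad x\to0.
\]

\noindent{\rm (iii) Conservation laws.} At spatial infinity $\rho$ decays exponentially and $\bu$ is bounded. The pair $(\rho,\bu)$ is a weak solution on $(-T,T)\times\R^3$, and its mass and energy are finite and constant on $[-T,T]$.
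\end{theorem}

\begin{corollary}\label{cor}
Let $1\le\gamma<6/5$.

\noindent{\rm (i)} For every continuous $\omega:[-1,0)\to(0,\infty)$, there is a smooth radial solution on $[-1,0)\times\R^3$, of finite mass and energy, whose density blows up at $(0,0)$ and satisfies $\rho(t,0)\ge\omega(t)$.

\noindent{\rm (ii)} For every compact $K\subset\R$, there is a weak solution with finite conserved mass and energy, defined on an open time interval containing $K$, whose singular set is exactly $K\times\{0\}$.
\end{corollary}

If finite regularity is allowed, we also obtain a continuum of power rates.

\begin{theorem}[Power rates]\label{power}
Let $1\le\gamma<6/5$ and let $k\ge1$ be an integer. There is $\nu_k$ such that, for every real $\nu\ge\nu_k$, the conclusions of Theorem \ref{main} hold for $\lambda_1(t)=|t|^\nu$, with $C^k$ in place of $C^\infty$ and with $N\le k$.
\end{theorem}

\noindent\emph{Comments on Theorem \ref{main}.}

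\medskip
\noindent\emph{1. On the rate.} Since $\lambda_1=(\lambda_1^{1/N})^N$, an admissible function vanishes to infinite order at each of its zeros. If $t_0\in K$, the central density thus exceeds every power of $|t-t_0|^{-1}$ as $t\to t_0$. Taking $\lambda_1(-T)>0$ makes the initial data smooth on all of $\R^3$.

\medskip
\noindent\emph{2. The two blowup limits.} By \eqref{profile}, $\lambda^a\rho(t,\lambda x)\to Q(|x|)$ locally uniformly as $t\to t_0\in K$ with $t\notin K$. At the self-similar scale one sees the singular equilibrium instead: as $\Theta\to0$,
\[
\big(\Theta^a\rho,\Theta^{a/2-1}\bu\big)(t_0+\Theta^{a/2}s,\Theta x)\longrightarrow(Q_*(|x|),0),\qquad x\ne0.
\]
The Mach number $|\bu|/c$ is $O(\eps^{\kappa/2})$ on $|x|\le r_0$ and tends to zero at the centre.

\medskip
\noindent\emph{3. The singular isothermal sphere.} For $\gamma=1$, the state at the collapse time is Shu's initial state up to an error that vanishes to infinite order at the centre. The error is also arbitrarily small on any given ball. No point mass forms. Depending on $\lambda_1$, the core may afterwards remain singular or rebound and become smooth again.

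\medskip
\noindent\emph{4. On the assumption $\gamma<6/5$.} The exponents that govern the tail \eqref{tail} are
\begin{equation}\label{exponents}
-\kappa\pm i\sqrt{1+2\kappa-\kappa^2}.
\end{equation}
They are not real, which is the failure of the Joseph--Lundgren condition. We use only that their real part is negative, and this is the condition $\gamma<6/5$.

\medskip
\noindent\emph{5. What is not proved.} The data contain carefully arranged incoming sound waves. We prove no stability, and we expect the solutions to be highly unstable. The theorem therefore says that the quasi-static evolution is possible, not that it is typical. We make no claim about uniqueness after the first singular time, or about $\gamma\ge6/5$.

\subsection{Strategy of the proof}

We adopt the plan of \cite{Li}. The scale is prescribed, and the rescaled equilibrium is corrected by solving linearized ordinary differential equations outward from the centre. The remaining error is removed by an energy estimate with a polynomial loss. Two changes are needed.

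First, for an admissible scale, the factor $\lambda^\kappa$ in the tail of $Q_\lambda$ absorbs any number of time derivatives. The inner expansion therefore remains valid on a ball of fixed radius, and no self-similar region appears. To state the outcome, let $D=r\partial_r$. Throughout, $Z$ denotes a product of the operators $\partial_t$ and $D$, and $|Z|$ is the number of its factors. We put $\Omega=\{t:\lambda_1(t)>0\}$.

\begin{proposition}\label{approx}
Let $\lambda_1\le1$ be admissible with compact support, and let $\lambda=\eps\lambda_1$ with $0<\eps\le1$. There are smooth functions
\[
\bar\rho=Q_{\lambda(t)}e^{w},\qquad\bar u=rU,\qquad\bar m=\int_0^r\bar\rho\,s^2\ud s
\]
on $\R\times(0,4]$ with the following properties. We write $\bar\sigma=\log\bar\rho$ and $\bar c=\bar\rho^{\beta/2}$, and all constants are independent of $\eps$.

\noindent{\rm (i)} For $t\in\Omega$, $w$ and $U$ are smooth functions of $(t,r^2)$ up to $r=0$. For every $Z$,
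\begin{equation}\label{approx bounds}
|Zw|\le C_Z\lambda^{\kappa/2}r^{3/2},\qquad|ZU|+|Z\partial_t\bar\sigma|\le C_Z\lambda^{\kappa/2}r^{-\kappa}.
\end{equation}

\noindent{\rm (ii)} One has $\partial_t\bar m=-r^2\bar\rho\bar u$, so the first and third equations of \eqref{radial} hold. The error
\[
F=\frac r{\bar c^2}\Big(\partial_t\bar u+\bar u\partial_r\bar u+\bar c^2\partial_r\bar\sigma+\frac{\bar m}{r^2}\Big)
\]
satisfies $|ZF|\le C_{Z,N}\lambda^{\kappa/2}r^N$ for all $Z$ and $N$.

\noindent{\rm (iii)} As $\eps\to0$, $(\bar\sigma,\bar u,\bar m)\to(\log Q_*,0,m_*)$ uniformly on $\R\times[\frac12,4]$, with all derivatives.
\end{proposition}

This is proved in Section \ref{sec2}. The second change concerns the remainder. Without coercivity, an estimate in time would lose an exponential of $\int\rho(t,0)^{1/2}\ud t$. However, a subsonic radial flow is also hyperbolic with $r$ as the evolution variable. In that direction the coefficients are $O(1/r)$, so the loss is only a power of $r$, and $F$ vanishes faster than any power. Section \ref{sec3} uses this to construct an exact solution for $r\le4$. In Section \ref{sec4} we attach an envelope of finite mass and prove the main results.

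Several of these devices are known in other settings. Exchanging time and space is standard in the boundary control of one-dimensional hyperbolic systems \cite{LiRao}. Solving away from a singular boundary by a high-order formal solution and weighted energy estimates is the Fuchsian method \cite{Rendall,ABIL}. Scales that vanish to infinite order on an arbitrary closed set were used by Simon \cite{Simon} to prescribe singular sets of minimal hypersurfaces; see also \cite{JLY} for harmonic maps.

\section{Approximate solution in the inner region}\label{sec2}

\subsection{General scheme of the construction}\label{sec2.1}

In this section and the next, $\lambda$ is as in Proposition \ref{approx} and $0<r\le4$. Constants may depend on $\lambda_1$ but not on $\eps$. On $\Omega$ we have
\begin{equation}\label{log lambda}
|\partial_t^j\log\lambda|\le C_{j,\eta}\lambda^{-\eta},\qquad j\ge1,\ \eta>0.
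\end{equation}
Indeed, $f=\lambda_1^{\eta/j}\le1$ has bounded derivatives. The function $\partial_t^j\log\lambda=(j/\eta)\partial_t^j\log f$ is a linear combination of products of at most $j$ quotients $f^{(i)}/f$. It is thus bounded by $Cf^{-j}\le C\lambda^{-\eta}$.

The following form of \eqref{tail} is classical \cite{Chandra,JL}; a proof is included in Appendix \ref{app}.

\begin{lemma}\label{lem Q}
The function $Q$ is positive and is a smooth function of $\xi^2$ for $\xi\in[0,\infty)$. For every $k\ge0$,
\[
\big|(\xi\partial_\xi)^k\log(Q/Q_*)(\xi)\big|\le C_k\xi^{-\kappa},\qquad\xi\ge1.
\]
\end{lemma}

Consequently $Q$ is comparable to $(1+\xi)^{-a}$. The functions
\[
G(\xi)=-\xi Q'(\xi)/Q(\xi),\qquad V(\xi)=\xi^2Q(\xi)^{1-\beta}
\]
are smooth in $\xi^2$, vanish at $0$, and satisfy
\begin{equation}\label{GV}
\big|(\xi\partial_\xi)^k(G-a)\big|+\big|(\xi\partial_\xi)^k\big(V-a(3-a)\big)\big|\le C_k(1+\xi)^{-\kappa}.
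\end{equation}

Until the end of Subsection \ref{sec2.2} we take $t\in\Omega$. Put $\xi=r/\lambda(t)$, $\rho_0=Q_{\lambda(t)}(r)$ and $\sigma_0=\log\rho_0$. Since $a(1-\beta)=2$,
\begin{equation}\label{sigma0}
D\sigma_0=-G(\xi),\qquad\partial_t\sigma_0=(\log\lambda)'\big(G(\xi)-a\big),\qquad r^2\rho_0^{1-\beta}=V(\xi).
\end{equation}
Introduce the averaging operator
\begin{equation}\label{def A}
\cA f=\frac1{r^3\rho_0}\int_0^r\rho_0f\,s^2\ud s=\int_0^1\theta^2\frac{Q(\theta\xi)}{Q(\xi)}f(t,\theta r)\ud\theta.
\end{equation}
Equation \eqref{LE} says that $V\cA1=G$.

We look for a density $\rho=\rho_0e^w$. Its mass function is $m=r^3\rho_0\cA(e^w)$. We define the velocity by $\partial_tm=-r^2\rho u$, which gives
\[
u=rU(w),\qquad U(w)=-e^{-w}\cA\big(e^w\partial_t(\sigma_0+w)\big).
\]
The first and third equations of \eqref{radial} then hold. After multiplication by $r\rho_0^{-\beta}$, the left side of the second one becomes
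\begin{equation}\label{def N}
\cN(w)=r^2\rho_0^{-\beta}\big(\partial_tU+U^2+U\,DU\big)+e^{\beta w}(Dw-G)+V\cA(e^w),
\end{equation}
where $U=U(w)$. The last two terms cancel at $w=0$, and their linearization there is
\[
Lz=Dz-\beta Gz+V\cA z.
\]
The first term carries a factor $r^2$ and will be treated as a perturbation.

\subsection{Analysis of the correctors}\label{sec2.2}

We consider functions of $(t,r)$, depending on $\eps$, that are \emph{regular}: smooth in $(t,r^2)$ for $t\in\Omega$ and $0\le r\le4$. We write
\[
\begin{aligned}
f\in\cM&\quad\text{if}\quad|Zf|\le C_{Z,\eta}\lambda^{-\eta},\\
f\in\cS^b&\quad\text{if}\quad|Zf|\le C_{Z,\eta}\lambda^{\kappa-\eta}r^b,
\end{aligned}
\]
for all $Z$ and all $\eta>0$. Both classes are stable under $\partial_t$ and $D$. Since $\lambda\le1$, the Leibniz rule gives
\[
\cM\cdot\cM\subset\cM,\qquad\cM\cdot\cS^b\subset\cS^b,\qquad\cS^b\cdot\cS^{b'}\subset\cS^{b+b'}.
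\]
Moreover $r^2\cS^b\subset\cS^{b+2}$, $\cS^b\subset\cS^{b'}$ for $b\ge b'$, and $\cS^0\subset\cM$. Elements of $\cS^0$ are bounded, so any smooth function of finitely many of them lies in $\cM$.

On functions of $\xi$, the operator $D$ acts as $\xi\partial_\xi$, and $\partial_t$ acts as $-(\log\lambda)'\xi\partial_\xi$. By \eqref{log lambda}--\eqref{sigma0} and $\xi^{-\kappa}=\lambda^\kappa r^{-\kappa}$,
\begin{equation}\label{members}
G,\ V,\ \rho_0^{-\beta}\in\cM,\qquad\partial_t\sigma_0\in\cM\cap\cS^{-\kappa}.
\end{equation}
For $\rho_0^{-\beta}$ we have also used that it is bounded by $C(\lambda+r)^{a\beta}\le C$. The last inclusion is where the algebraic tail of $Q$ enters.

\begin{lemma}\label{lem A}
The operator $\cA$ preserves $\cM$, and it preserves $\cS^b$ for $b\ge-\kappa$.
\end{lemma}

\begin{proof}
The kernel $k(\xi,\theta)=\theta^2Q(\theta\xi)/Q(\xi)$ is smooth in $(\xi^2,\theta)$, so $\cA$ preserves regularity. We have $k\le C\theta^{2-a}$ and $\xi\partial_\xi k=(G(\xi)-G(\theta\xi))k$. Hence $|Zk|\le C\lambda^{-\eta}\theta^{2-a}$. The operators $Z$ commute with $r\mapsto\theta r$, and $\theta^{2-a+b}$ is integrable on $(0,1)$ because $2-a-\kappa=-\frac12$. The claim follows from \eqref{def A}.
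\end{proof}

\begin{lemma}\label{lem L}
For $b>0$ there is a linear map $L^{-1}:\cS^b\to\cS^b$ such that $LL^{-1}f=f$.
\end{lemma}

\begin{proof}
With $y=\cA z$, the equation $Lz=f$ becomes
\begin{equation}\label{ODE}
D\binom zy=\mathbf H(\xi)\binom zy+\binom f0,\qquad
\mathbf H=\begin{pmatrix}\beta G&-V\\1&G-3\end{pmatrix}.
\end{equation}
For $\tau\ge0$, let $\Pi(\xi,\tau)$ be the matrix that carries solutions of the homogeneous system from $e^{-\tau}\xi$ to $\xi$. It satisfies
\[
\partial_\tau\Pi(\xi,\tau)=\Pi(\xi,\tau)\mathbf H(e^{-\tau}\xi),\qquad\Pi(\xi,0)=I,
\]
so it is smooth in $(\xi^2,\tau)$, including at $\xi=0$.

The matrix $\mathbf H(0)$ has eigenvalues $0$ and $-3$. The limit $\mathbf H(\infty)$ has trace $-2\kappa$ and determinant $1+2\kappa$, hence the eigenvalues \eqref{exponents}. Both matrices generate bounded semigroups. Furthermore, $\mathbf H-\mathbf H(0)$ is integrable on $(0,1)$ and $\mathbf H-\mathbf H(\infty)$ is integrable on $(1,\infty)$, for the measure $\mathrm d\xi/\xi$. Gronwall's lemma gives $|\Pi|\le C$ for all $\xi$ and $\tau$.

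Let $\partial$ be either $\xi\partial_\xi$ or the derivative with respect to $\xi^2$. All $\partial^k\mathbf H$ are bounded, and
\[
\partial\Pi(\xi,\tau)=\int_0^\tau\Pi(\xi,s)\,\partial\big[\mathbf H(e^{-s}\xi)\big]\,\Pi(e^{-s}\xi,\tau-s)\ud s.
\]
By induction, $|\partial^k\Pi|\le C_k(1+\tau)^k$. Now define
\[
\binom zy(t,r)=\int_0^\infty\Pi(\xi,\tau)\binom{f(t,e^{-\tau}r)}0\ud\tau.
\]
This solves \eqref{ODE}. Since $|Z\Pi|\le C\lambda^{-\eta}(1+\tau)^{|Z|}$ and $(1+\tau)^{|Z|}e^{-b\tau}$ is integrable, $z$ and $y$ satisfy the bounds defining $\cS^b$. They are regular as well. Indeed, $f$ vanishes at $r=0$, so $f=r^2\tilde f(t,r^2)$ with $\tilde f$ smooth, and the integrand contains the factor $e^{-2\tau}$.

The second row of \eqref{ODE} reads $D(r^3\rho_0y)=r^3\rho_0z$, so $y=\cA z$. The first row is then $Lz=f$.
\end{proof}

\begin{lemma}\label{lem N}
One has $\cN(0)\in\cS^{3/2}$. If $w\in\cS^{3/2}$ and $z\in\cS^b$ with $b\ge\frac32$, then $U(w)\in\cM\cap\cS^{-\kappa}$ and
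\[
\cN(w+z)-\cN(w)-Lz\in\cS^{b+3/2}.
\]
\end{lemma}

\begin{proof}
The claim on $U(w)$ follows from \eqref{members} and Lemma \ref{lem A}. Hence $\cN(0)\in\cS^{2-\kappa}\subset\cS^{3/2}$. For any constant $\theta$,
\[
e^{\theta(w+z)}-e^{\theta w}-\theta z=\theta z\int_0^1\big(e^{\theta(w+sz)}-1\big)\ud s\in\cS^{b+3/2}.
\]
It follows that the increment of the last two terms of \eqref{def N} equals $Lz$ modulo $\cS^{b+3/2}$. It also follows, using $\partial_t\sigma_0\in\cM$, that $U(w+z)-U(w)\in\cS^b$. Since $U(w)$ and $U(w+z)$ lie in $\cM$, the increment of the first term of \eqref{def N} lies in $\cS^{b+2}$.
\end{proof}

Define $w_0=0$ and
\begin{equation}\label{iteration}
z_n=-L^{-1}\cN(w_n),\qquad w_{n+1}=w_n+z_n.
\end{equation}
Lemmas \ref{lem L} and \ref{lem N} give, by induction,
\begin{equation}\label{orders}
w_n\in\cS^{3/2},\qquad\cN(w_n),\ z_n\in\cS^{3(n+1)/2}.
\end{equation}

\subsection{Estimate of the approximate solution}

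\begin{proof}[Proof of Proposition \ref{approx}]
{\bf Step 1. Summation of the correctors.} We use Borel's method. Let
\[
|f|_{b,n}=\max_{|Z|\le n}\ \sup_{\eps,t,r}\ \lambda^{-\kappa+\frac1{n+1}}r^{-b}|Zf|.
\]
These seminorms increase with $n$, and their finiteness expresses the bounds defining $\cS^b$. Take a smooth $\chi$ equal to $1$ near $0$ and vanishing on $[1,\infty)$. Put $\chi_n(r)=\chi(r/\delta_n)$ with $0<\delta_n<1$. The functions $D^k\chi_n$ are bounded independently of $\delta_n$, so \eqref{orders} gives $|\chi_nz_n|_{3n/2,n}\le C_n\delta_n^{3/2}$. Choose $\delta_n\to0$ so that this is at most $2^{-n}$, and set
\[
w=\sum_{n\ge0}\chi_nz_n.
\]
The sum is locally finite for $r>0$. In the decomposition
\[
w-w_n=\sum_{j<n}(\chi_j-1)z_j+\sum_{j\ge n}\chi_jz_j,
\]
the first sum vanishes near $r=0$, and the second converges in every seminorm $|\cdot|_{3(n+1)/2,k}$. Thus $w-w_n$ obeys the bounds of $\cS^{3(n+1)/2}$. In particular, its derivatives of any fixed order in $(t,r^2)$ tend to $0$ as $r\to0$, once $n$ is large. Since each $w_n$ is regular, so is $w$. Therefore $w\in\cS^{3/2}$ and $w-w_n\in\cS^{3(n+1)/2}$.

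The operator $L$ preserves $\cS^b$ for $b>0$. Lemma \ref{lem N} with $z=w-w_n$ therefore gives $\cN(w)\in\cS^{3(n+1)/2}$ for every $n$. With $U=U(w)$ and $F=e^{-\beta w}\cN(w)$, we obtain (i) and (ii) for $t\in\Omega$.

\smallskip
{\bf Step 2. Extension to the singular times.} For $t\notin\Omega$, set $(\bar\rho,\bar u,\bar m)=(Q_*,0,m_*)$. On $\Omega$ we have
\[
\bar m=r\rho_0^\beta\big(G+V\cA(e^w-1)\big),\qquad m_*=a\,rQ_*^\beta.
\]
Fix $\delta>0$. By Lemma \ref{lem Q}, \eqref{log lambda} and Step 1, every derivative of
\[
\bar\sigma-\log Q_*,\qquad\bar u,\qquad\bar m-m_*
\]
is $O(\lambda^{\kappa/2})$ on the set where $r\ge\delta$ and $0<\lambda\le\delta$. This proves (iii) on $\Omega$. Also $\lambda^{\kappa/2}=O(\operatorname{dist}(t,\R\setminus\Omega)^2)$, because this function is smooth and nonnegative. The three differences therefore extend smoothly by zero, and all their derivatives vanish for $t\notin\Omega$. Since $(Q_*,0,m_*)$ solves \eqref{radial}, all the assertions hold for $t\in\R$.
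\end{proof}

\section{Exact solution in the inner region}\label{sec3}

The purpose of this section is to remove the error $F$.

\begin{proposition}\label{exact}
For $\eps$ sufficiently small, \eqref{radial} has a smooth solution $(\sigma,u,m)$ on $\R\times(0,4]$ such that, for all $Z$ and $N$,
\begin{equation}\label{flat}
|Z(\sigma-\bar\sigma)|+|Z(u-\bar u)|+|Z(m-\bar m)|\le C_{Z,N}\,\eps^{\kappa/2}r^N.
\end{equation}
Moreover, $\partial_tm+u\partial_rm=0$.
\end{proposition}

We shall use the classical local theory of symmetric hyperbolic systems in the following form; see \cite{Kato} and \cite[Chapter 2]{Majda}.

\begin{lemma}\label{local}
Let $I$ be a compact interval, $s_0\in I$ and $\delta>0$. Consider
\[
\partial_sY+S(s,y,Y)\partial_yY=H(s,y,Y),\qquad Y(s_0,\cdot)=0,\qquad y\in\R.
\]
Assume that $S$ is real and diagonal, and that $S$, $H$ and all their derivatives are bounded on $I\times\R\times\{|Y|\le\delta\}$. Then there is a smooth solution with $|Y|\le\delta$ and bounded derivatives for $s\in I$, $|s-s_0|\le s_1$. Here $s_1>0$ depends only on $\delta$ and the $C^3$ norms of $S$ and $H$.

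The solution continues in $I$ as long as $|Y|\le\delta/2$ and $\partial_yY$ stays bounded. Solutions of class $C^1$ are unique in domains of determinacy. In particular, $Y$ has compact support in $y$ if $H(\cdot,\cdot,0)$ does. If $S$ and $H$ only have bounded continuous derivatives up to order $J\ge4$, the same holds with a solution of class $C^{J-1}$.
\end{lemma}

\subsection{The equation for the remainder}

Let
\[
\ell(\sigma)=\int_0^\sigma e^{\beta s/2}\ud s,\qquad R_\pm=u\pm\ell(\sigma),
\]
so that $c=1+\frac\beta2\ell(\sigma)$. The first two equations of \eqref{radial} are equivalent to
\begin{equation}\label{Riemann}
\partial_tR_\pm+(u\pm c)\partial_rR_\pm\pm\frac{2cu}r+\frac m{r^2}=0.
\end{equation}
The approximate solution satisfies \eqref{Riemann} with right side $\bar c^2F/r$. We introduce $v=(v_+,v_-,v_0)$ by
\[
R_\pm=\bar R_\pm+\bar c\,v_\pm,\qquad m=\bar m+r\bar c^2v_0,
\]
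and abbreviate $p=\frac12(v_++v_-)$, $q=\frac12(v_+-v_-)$ and $\mu=\bar u/\bar c$. Since $\ell(\bar\sigma+\phi)-\ell(\bar\sigma)=\bar c\,\ell(\phi)$, we have
\begin{equation}\label{recover}
u=\bar u+\bar cp,\qquad\sigma=\bar\sigma+\ell^{-1}(q),\qquad c=\bar c\Big(1+\frac\beta2q\Big).
\end{equation}
Thus $u\pm c=\bar c\,b_\pm$, where $b_\pm=\mu\pm1+p\pm\frac\beta2q$. Subtracting the equations for $R_\pm$ and $\bar R_\pm$ and multiplying by $r/\bar c^2$, we find
\begin{equation}\label{eq vpm}
\begin{aligned}
b_\pm Dv_\pm+\bar c^{-1}r\partial_tv_\pm
&+\frac\beta2\big(\bar c^{-1}r\partial_t\bar\sigma+b_\pm D\bar\sigma\big)v_\pm
+\Big(p\pm\frac\beta2q\Big)\big(\bar c^{-1}D\bar u\pm D\bar\sigma\big)\\
&\pm\big(2p+\beta q(\mu+p)\big)+v_0=-F.
\end{aligned}
\end{equation}
The third equation of \eqref{radial} becomes
\begin{equation}\label{eq v0}
Dv_0+(1+\beta D\bar\sigma)v_0=r^2\bar\rho^{1-\beta}\big(e^{\ell^{-1}(q)}-1\big).
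\end{equation}
The approximate solution enters the coefficients only through
\[
\Gamma=\big(\bar u,\ D\bar u,\ r\partial_t\bar\sigma,\ D\bar\sigma,\ \bar c^{-1},\ r^2\bar\rho^{1-\beta}\big).
\]

\begin{lemma}\label{lem coeff}
Let $X$ be a product of the operators $D$ and $r\partial_t$. On $\R\times(0,4]$,
\[
|X\Gamma|\le C_X^*+C_X\eps^{\kappa/2},\qquad|\mu|\le C\eps^{\kappa/2},
\]
where $C_X^*$ depends only on $X$ and $\gamma$.
\end{lemma}

\begin{proof}
By \eqref{approx bounds} and $\kappa<1$, we have $X\bar u=O(\eps^{\kappa/2})$. For the same reason, $X\bar\sigma=O(\eps^{\kappa/2})$ whenever $X$ contains a factor $r\partial_t$. For $k\ge1$,
\[
D^k\bar\sigma=-(\xi\partial_\xi)^{k-1}G+O(\eps^{\kappa/2}),
\]
where $G$ is replaced by $a$ if $t\notin\Omega$. This treats the first four components.

The last two components are $\rho_0^{-\beta/2}e^{-\beta w/2}$ and $Ve^{(1-\beta)w}$, which are bounded as claimed. Their logarithms are linear combinations of $\bar\sigma$ and $\log r$, so their derivatives are bounded too.
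\end{proof}

Take $\eps$ so small that $|\mu|\le\frac14$ and $|F|\le1$. If $|v|\le\frac14$, then $|b_\pm|\ge\frac14$. After division by $b_\pm$, equations \eqref{eq vpm} and \eqref{eq v0} take the form
\begin{equation}\label{sideways}
Dv+S(\Gamma,v)\,r\partial_tv=B(\Gamma,v)v+\mathbf b(\Gamma,v)F.
\end{equation}
Here
\[
S=\operatorname{diag}\big((\bar cb_+)^{-1},(\bar cb_-)^{-1},0\big),\qquad\mathbf b=-\big(b_+^{-1},b_-^{-1},0\big),
\]
and $S$, $B$, $\mathbf b$ are smooth functions of their arguments that depend only on $\gamma$. This is a diagonal hyperbolic system with evolution variable $r$.

\subsection{Energy control}

For fixed $r$, define
\[
\|v\|_k^2=\sum_{j\le k}\int_\R\big|(r\partial_t)^jv\big|^2\,\frac{\mathrm dt}r.
\]
This is the usual $H^k$ norm in the variable $t/r$. The Sobolev and Moser inequalities \cite[Section 2.1]{Majda} therefore hold with constants independent of $r$.

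\begin{lemma}\label{energy}
Let $v$ solve \eqref{sideways} for $r_1\le r\le r_2\le4$, with compact support in $t$ and $v(\cdot,r_1)=0$. Assume that
\begin{equation}\label{bootstrap}
|v|+|r\partial_tv|\le\frac18.
\end{equation}
Then, for every $k\ge2$,
\begin{equation}\label{loss}
\|v(r)\|_k\le A_k\int_{r_1}^r\Big(\frac rs\Big)^{A_k}\|F(s)\|_k\,\frac{\mathrm ds}s.
\end{equation}
The constant $A_k$ depends only on $k$, $\gamma$ and the bounds for $(r\partial_t)^j\Gamma$ with $j\le k$.
\end{lemma}

\begin{proof}
The function $v^{(j)}=(r\partial_t)^jv$ satisfies
\[
Dv^{(j)}+S\,r\partial_tv^{(j)}=jv^{(j)}-\big[(r\partial_t)^j,S\big]r\partial_tv+(r\partial_t)^j(Bv+\mathbf bF).
\]
Split each of $S$, $B$, $\mathbf b$ into its value at $v=0$ and a remainder. By Lemma \ref{lem coeff}, the first part has bounded $r\partial_t$-derivatives. By Moser's inequality and \eqref{bootstrap}, the remainder has $\|\cdot\|_k$ norm at most $C\|v\|_k$, and it is bounded together with its first $r\partial_t$-derivative.

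The product and commutator estimates, with \eqref{bootstrap} and $|F|\le1$, now show that for $j\le k$ the right side has $\|\cdot\|_0$ norm at most $C(\|v\|_k+\|F\|_k)$. Since $S$ is diagonal,
\[
\Big|\int_\R v^{(j)}\cdot S\,r\partial_tv^{(j)}\,\frac{\mathrm dt}r\Big|
=\frac12\Big|\int_\R v^{(j)}\cdot(r\partial_tS)v^{(j)}\,\frac{\mathrm dt}r\Big|\le C\|v\|_k^2.
\]
Summing over $j$ gives $D\|v\|_k^2\le2A_k\|v\|_k(\|v\|_k+\|F\|_k)$. Gronwall's lemma yields \eqref{loss}.
\end{proof}

\subsection{Proof of Proposition \ref{exact}}

For $0<r_1<1$, solve \eqref{sideways} with $v(\cdot,r_1)=0$, using Lemma \ref{local} with $(s,y)=(r,t)$ and $\delta=\frac14$. The error $F$ has compact support in $t$, and hence so does $v$. By Proposition \ref{approx},
\[
\|F(r)\|_k\le C_{k,N}\eps^{\kappa/2}r^N\qquad\text{for all }k,N.
\]
As long as \eqref{bootstrap} holds, we may apply \eqref{loss} with $N>A_k$ and obtain
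\begin{equation}\label{v small}
\|v(r)\|_k\le C_{k,N}\eps^{\kappa/2}r^N,
\end{equation}
uniformly in $r_1$. Since $r\le4$, this holds for every $N$.

The case $k=2$ gives $|v|+|r\partial_tv|\le C\eps^{\kappa/2}$. This is at most $\frac1{16}$ for $\eps$ small, independently of $r_1$. By continuity and Lemma \ref{local}, the solution exists on $[r_1,4]$ and satisfies \eqref{bootstrap} there. Thus \eqref{v small} holds on $[r_1,4]$ for every $k$, with no further restriction on $\eps$.

Sobolev's inequality bounds $(r\partial_t)^jv$ pointwise. Using \eqref{sideways} and Lemma \ref{lem coeff} to express the $D$-derivatives, we get
\[
|Xv|\le C_{X,N}\eps^{\kappa/2}r^N
\]
for every product $X$ of $D$ and $r\partial_t$. By the Arzel\`a--Ascoli theorem, a subsequence converges as $r_1\to0$ to a smooth solution on $\R\times(0,4]$ with the same bounds.

Define $(\sigma,u)$ by \eqref{recover}, and put $m=\bar m+r\bar c^2v_0$. This solves \eqref{radial}. We have $|X\bar c|\le C_X\bar c\le C_Xr^{1-a/2}$, and each $\partial_t=r^{-1}(r\partial_t)$ costs one power of $r$. Hence \eqref{flat} follows.

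Finally, the first and third equations of \eqref{radial} show that $\partial_tm+r^2\rho u$ is independent of $r$. This quantity vanishes for the approximate solution, so by \eqref{flat} it tends to $0$ as $r\to0$. It is therefore zero, and $\partial_tm+u\partial_rm=0$. \qed

\section{Exact solution in the whole space}\label{sec4}

\subsection{The remote region}

In radial symmetry, exterior matter exerts no gravitational force on the core. This allows us to attach an envelope without changing the inner solution.

\begin{lemma}\label{envelope}
There is $T_0\in(0,1)$, depending only on $\gamma$, with the following property. Let $(\sigma,u,m)$ be a smooth solution of \eqref{radial} and of $\partial_tm+u\partial_rm=0$ on $[-1,1]\times[\frac12,4]$. Assume that its $C^4$ distance from $(\log Q_*,0,m_*)$ is at most $1$. Then its restriction to $[-T_0,T_0]\times[\frac12,2]$ extends to a smooth solution of the same equations on $[-T_0,T_0]\times[\frac12,\infty)$. For this extension $u$ and $m$ are bounded and $0<\rho\le Ce^{-r}$.
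\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty((\frac12,4))$ with $\zeta=1$ on $[1,3]$. Define, for $r\in\R$,
\[
\sigma^\circ=\zeta\sigma(0,\cdot)-(1-\zeta)\sqrt{1+r^2},\qquad u^\circ=\zeta u(0,\cdot),\qquad m^\circ=m(0,1)+\int_1^re^{\sigma^\circ}s^2\ud s.
\]
These data agree with the given solution on $[1,3]$. Put $R_\pm^\circ=u^\circ\pm\ell(\sigma^\circ)$. Let $\iota(r)$ be smooth, bounded with all its derivatives, and equal to $1/r$ for $r\ge1$. We solve
\begin{equation}\label{outer}
\partial_tR_\pm+(u\pm c)\partial_rR_\pm\pm2\iota cu+\iota^2m=0,\qquad\partial_tm+u\partial_rm=0,
\end{equation}
with data $(R_\pm^\circ,m^\circ)$, where $u=\frac12(R_++R_-)$ and $c=1+\frac\beta4(R_+-R_-)$.

The functions $u^\circ$, $e^{\beta\sigma^\circ/2}$, $m^\circ$ and $\partial_rR_\pm^\circ$ are bounded with all their derivatives, and their $C^3$ norms are controlled in terms of $\gamma$. Lemma \ref{local} therefore applies to $Y=(R_\pm-R_\pm^\circ,m-m^\circ)$. It gives a solution for $|t|\le T_0$ on which $|u|+|c|\le C_0$, with $T_0$ and $C_0$ depending only on $\gamma$. Enlarge $C_0$ so that it also bounds $|u|+c$ for the given solution, and decrease $T_0$ so that $C_0T_0\le\frac14$. By local uniqueness, the two solutions coincide for $\frac54\le r\le\frac{11}4$.

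A particle path through a point with $r\ge\frac32$ remains in $r\ge\frac54$. Along it, \eqref{outer} gives
\[
(\partial_t+u\partial_r)c=-\frac\beta2c\Big(\partial_ru+\frac{2u}r\Big).
\]
Thus $c$ stays positive and $\sigma=\ell^{-1}(\frac12(R_+-R_-))$ is well defined. It satisfies the first two equations of \eqref{radial}. By the first one, $\sigma$ changes by a bounded amount along each path, so $\rho\le Ce^{-r}$. Finally, $f=\partial_rm-r^2\rho$ solves $\partial_tf+\partial_r(uf)=0$ and vanishes at $t=0$. Hence $f=0$, which is the third equation.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\bf Step 1. Reduction.} Choose $\Theta$ so that $\Theta^{a/2}T_0\ge T$ and $2\Theta\ge r_0$. The scaling \eqref{scaling} replaces a scale $\lambda(t)$ by $\Theta\lambda(\Theta^{-a/2}t)$ and preserves admissibility. We may therefore assume that $T=T_0$ and $r_0=2$.

Take $0\le\delta\in C_c^\infty(\R)$ with $\delta=1$ on $[-T_0,T_0]$, and multiply $\lambda_1$ by the admissible cutoff $\exp(1-1/\delta)$. This gives $\lambda_1$ compact support without changing it on $[-T_0,T_0]$. After absorbing a constant into $\eps$, we also have $\lambda_1\le1$.

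\smallskip
{\bf Step 2. Regularity and profile.} For small $\eps$, take the solution of Proposition \ref{exact}. By Proposition \ref{approx}(iii) and \eqref{flat}, it satisfies the hypotheses of Lemma \ref{envelope}. We obtain a smooth solution of \eqref{radial} on $[-T_0,T_0]\times(0,\infty)$ that agrees with the inner solution for $r\le2$. Since $m\to0$ as $r\to0$, it solves \eqref{EP} for $x\ne0$.

For $t\in\Omega$, the functions $\bar\sigma(t,|x|)$ and $\bar u\,x/r=Ux$ are smooth across $x=0$. By \eqref{flat}, the corrections vanish there to infinite order with all their derivatives. Thus $(\rho,\bu)$ is smooth away from $K\times\{0\}$. Since $w(t,0)=0$, we have $\rho(t,0)=\lambda(t)^{-a}$. The bounds \eqref{profile} follow from \eqref{approx bounds} and \eqref{flat}. This proves (i) and (ii).

\smallskip
{\bf Step 3. Conservation laws.} Uniformly in $t$, for $r\le1$,
\begin{equation}\label{centre}
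\rho\le Cr^{-a},\qquad m\le Cr^{3-a},\qquad|u|\le Cr^{1-\kappa}.
\end{equation}
The momentum flux
\[
\mathbb T=\rho\bu\otimes\bu+PI+\nabla\Phi\otimes\nabla\Phi-\frac12|\nabla\Phi|^2I
\]
is thus $O(r^{2-2a})$. It is locally integrable because $2a<5$.

Test \eqref{EP} on $\{|x|>\delta\}$ and let $\delta\to0$. The boundary terms in the Poisson and continuity equations are $O(\delta^{3-a})$ and $O(\delta^{3-a-\kappa})=O(\delta^{1/2})$. For the momentum equation, radial symmetry gives $\mathbb Tn=\tau(t,\delta)n$ on the sphere, with a scalar $\tau=O(\delta^{2-2a})$. For every smooth vector field $\varphi$ one has $\int_{|x|=\delta}\varphi\cdot n=O(\delta^3)$. This boundary term is therefore $O(\delta^{2\kappa})$. Hence $(\rho,\bu)$ is a weak solution and its mass is conserved.

Since $m^2/r\to0$ at $0$ and at infinity, integration by parts gives
\[
E=4\pi\int_0^\infty\mathcal E\,r^2\ud r,\qquad\mathcal E=\frac12\rho u^2+e(\rho)-\frac{\rho m}r.
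\]
From \eqref{radial} and $\partial_tm+u\partial_rm=0$ we obtain, for $r>0$,
\[
\partial_t(r^2\mathcal E)+\partial_r\big(r^2u(\mathcal E+P)\big)=0.
\]
By \eqref{centre}, $|\mathcal E|+P\le Cr^{2-2a}(1+|\log r|)$ for $r\le1$. The energy is therefore finite, and the flux at $r=\delta$ is $O(\delta^\kappa|\log\delta|)$. The flux also vanishes at infinity, by Lemma \ref{envelope}. Hence $E$ is constant. \qed

\subsection{Proof of Corollary \ref{cor}}

Let $K\subset\R$ be compact. Choose nonnegative functions $\phi_j\in C_c^\infty(\R\setminus K)$, $j\ge1$, whose positivity sets cover $\R\setminus K$. Put $\delta=\sum_jc_j\phi_j$, with $c_j>0$ and $\|c_j\phi_j\|_{C^j}\le2^{-j}$. Then $\lambda_1=\exp(-1/\delta)$ is admissible and has zero set $K$. Theorem \ref{main} with $T$ large gives (ii), since the density is unbounded near each point of $K\times\{0\}$.

For (i), take $K=\{0\}$ and decrease the $c_j$ so that $c_j\phi_j\le2^{-j}/\omega$ on $[-1,0)$. For $\eps\le1$ we get $\rho(t,0)\ge e^{a/\delta(t)}\ge1/\delta(t)\ge\omega(t)$. \qed

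\subsection{Proof of Theorem \ref{power}}

We stop the iteration \eqref{iteration} after finitely many steps and keep track of the loss. After the reduction in Step 1 of the proof of Theorem \ref{main}, $\lambda_1$ is $|t|^\nu$ times an admissible cutoff equal to a positive constant near $0$. In place of \eqref{log lambda} we have
\[
|\partial_t^j\log\lambda|\le C_j\lambda^{-j/\nu},\qquad j\ge1.
\]
For an integer $i\ge0$, define $\cM_i$ and $\cS_i^b$ as in Subsection \ref{sec2.2}, but with $\lambda^{-\eta}$ replaced by $\lambda^{-(i+j)/\nu}$. Here $j$ is the number of factors $\partial_t$ in $Z$. The proofs of that subsection give the following rules.
\begin{itemize}
\item One has $G,V,\rho_0^{-\beta}\in\cM_0$ and $\partial_t\sigma_0\in\cM_1\cap\cS_1^{-\kappa}$.
\item The operators $D$, $\cA$ and $L^{-1}$ preserve the index $i$, and $\partial_t$ raises it by one. Indices add under multiplication.
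\item If $i\le\kappa\nu$, then $\cS_i^0\subset\cM_0$. Elements of $\cM_0$ are bounded, and smooth functions of them lie in $\cM_0$.
\end{itemize}
Each step of \eqref{iteration} uses finitely many of these operations. Hence there are integers $i_n$, independent of $\nu$, such that for $\kappa\nu\ge i_n$,
\[
w_n\in\cS_{i_n}^{3/2},\qquad U(w_n),\ \partial_t(\sigma_0+w_n)\in\cS_{i_n}^{-\kappa},\qquad e^{-\beta w_n}\cN(w_n)\in\cS_{i_n}^{3(n+1)/2}.
\]

Fix $J=k+10$. If $\kappa\nu\ge2(i_n+J)$, then Proposition \ref{approx} holds with $w=w_n$, for $|Z|\le J$ and $N=3n/2$, with functions of class $C^J$. Step 2 of its proof still applies, because $\lambda^{\kappa/2}$ vanishes at least to second order on $\R\setminus\Omega$.

By Lemma \ref{lem coeff}, for $\eps$ small enough we have $|X\Gamma|\le C_X^*+1$ for all $X$ with at most $J-1$ factors. The constants $A_j$ of Lemma \ref{energy}, for $2\le j\le J-3$, are then bounded by a number $A$ that depends only on $k$ and $\gamma$. We choose $n\ge A+4J$, then $\nu_k=2(i_n+J)/\kappa$, and finally $\eps$ in terms of $\nu\ge\nu_k$.

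We have $\|F\|_{J-3}\le C\eps^{\kappa/2}r^{(3n-1)/2}$, and this exponent exceeds $A$. The proof of Proposition \ref{exact} therefore gives a solution of class $C^{J-5}$ that satisfies \eqref{flat} for $|Z|\le J-5$ and $N\le J$. The proof of Lemma \ref{envelope} extends it with regularity $C^{J-7}\subset C^k$. Steps 2 and 3 in the proof of Theorem \ref{main} apply without change. \qed

\appendix

\section{Asymptotics of the Lane--Emden equilibrium}\label{app}

\begin{proof}[Proof of Lemma \ref{lem Q}]
Let $h(\rho)=\int_1^\rho s^{\beta-1}\ud s$. Equation \eqref{LE} is the radial form of $\Delta h(Q)+Q=0$. It has a unique smooth radial solution near the origin with $Q(0)=1$. As long as $Q>0$, put
\[
s=\log\xi,\qquad z=\log(Q/Q_*),\qquad y=h(e^z).
\]
Using $a\beta=a-2$ and $c_*^{1-\beta}=a(3-a)$, we find
\begin{equation}\label{EF}
\ddot y+2\kappa\dot y+a(3-a)\big(e^z-e^{\beta z}\big)=0,\qquad\dot y=e^{\beta z}\dot z.
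\end{equation}
Define
\[
W(z)=a(3-a)\int_0^z\big(e^\theta-e^{\beta\theta}\big)e^{\beta\theta}\ud\theta,\qquad\mathcal H=\frac12\dot y^2+W(z).
\]
Then $\dot{\mathcal H}=-2\kappa\dot y^2$. The function $W$ decreases on $(-\infty,0]$, increases on $[0,\infty)$, and tends to infinity at $+\infty$.

If $\beta=0$, then $W(-\infty)=\infty$. If $\beta>0$, then $W(-\infty)$ is finite. In that case $z\to-\infty$ and $\dot z\to a$ as $s\to-\infty$, so $\mathcal H\to W(-\infty)$, and $\mathcal H$ is strictly decreasing for $s$ very negative. In both cases $\mathcal H(s_0)<W(-\infty)$ for some $s_0$. The orbit $(z,\dot z)$ then stays in a compact set for $s\ge s_0$. Thus $Q$ is global and positive. By LaSalle's principle, the orbit converges to the only equilibrium $(0,0)$.

The linearization of \eqref{EF} at that point is $\ddot y+2\kappa\dot y+(1+2\kappa)y=0$, with the simple characteristic roots \eqref{exponents}. Linearized stability first gives $|y|+|\dot y|\le Ce^{-3\kappa s/4}$. The nonlinear remainder is then $O(e^{-3\kappa s/2})$, and variation of constants improves the bound to $Ce^{-\kappa s}$. Differentiating \eqref{EF} gives the same bound for all derivatives of $z$.
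\end{proof}

\end{document}
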